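\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\SC}{\textsc{Santa Claus}}
\newcommand{\MA}{\textsc{Max-Min Degree Arborescence}}
\newcommand{\MM}{\textsc{Min Makespan}}
\newcommand{\cmins}{C_{\min}^*}
\newcommand{\Pack}{\mathsf{Pack}}
\newcommand{\Branch}{\mathsf{Branch}}
\newcommand{\Block}{\mathsf{Block}}
\newcommand{\Jump}{\mathsf{Jump}}
\newcommand{\Solve}{\mathsf{Solve}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\def\eod{\vrule height 6pt width 5pt depth 0pt}
\newenvironment{proof}{\noindent {\bf Proof:}}{\hfill\eod\medskip}

\title{A Square-Root Running-Time Exponent for Max-Min Arborescences and for Santa Claus with Short Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \SC{} problem has a polynomial-time $2$-approximation if a trusted oracle names the machines that receive long jobs. Without advice, the best known trade-off dates from 2009: an $n^\epsilon$-approximation in time $n^{O(1/\epsilon)}$, and a polylogarithmic approximation in time $n^{O(\log n/\log\log n)}$. These are also the best known running times for \MA{}, the special case regarded as the bottleneck of the problem. The reason is that the known algorithms pay a factor of $n$ for each layer of a solution tree.

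We show that roughly the square root of this exponent suffices. For \MA{} we give an $n^\epsilon$-approximation in time $n^{O(\epsilon^{-1/2}\log(1/\epsilon))}$ and, for every fixed $\delta>0$, a polylogarithmic approximation in time $n^{O((\log n)^{1/2+\delta})}$. The same bounds hold for \SC{} with arbitrary unrelated values, provided that the graph formed by the long jobs and their machines has no long path. The search for the tree is combinatorial. Its main tool is a way of crossing a whole block of layers with only polynomially many recursive calls. Instances with long paths of long jobs remain open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Max-min fair allocation on unrelated machines, known as the \SC{} problem, is among the least understood problems in approximation algorithms. Schieber, Shachnai, and Tamir~\cite{SST26} recently showed where its difficulty lies. One trusted bit per machine, which says whether the machine receives a long job in an optimal allocation, is enough for a polynomial-time $2$-approximation.

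This paper asks how much time it takes to manage without these bits. The best known answer is the algorithm of Chakrabarty, Chuzhoy, and Khanna~\cite{CCK09}, which attains ratio $n^\epsilon\,\mathrm{polylog}\,n$ in time $n^{O(1/\epsilon)}$. The exponent has a simple explanation. A machine without a long job needs many short jobs. Each of these may be the long job of another machine, which then needs many short jobs of its own. A solution therefore contains a tree, whose depth can be reduced to about $1/\epsilon$ at a loss of $n^\epsilon$. Whether a vertex can be used in this tree depends on all of its ancestors, and the known algorithms enumerate the possible sequences of ancestors. Bamas~\cite{Bamas25} gave evidence that lift-and-project methods need a number of rounds linear in the depth.

We show that most of this enumeration can be avoided. For the tree problem itself, and for a class of \SC{} instances that contains it, the exponent drops from $1/\epsilon$ to about $\sqrt{1/\epsilon}$.

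\paragraph{Problems Studied.}
In the \SC{} problem there are $m$ machines, $n$ jobs, and a value $p_{ij}\ge0$ for each machine $i$ and job $j$. Each job goes to at most one machine, and the load of a machine is the total value of its jobs. We seek to maximize the smallest load, and denote the optimum by $\cmins$. We may assume that $n\ge\max\{m,4\}$. Logarithms are to base $2$.

Given a target $\tau>0$ and a ratio $\alpha$, a pair $(i,j)$ is \emph{long} if $p_{ij}\ge\tau/\alpha$, and \emph{short} otherwise. A \emph{chain} is a simple path in the bipartite graph of long pairs. The instance has \emph{chain length} at most $\ell$ if no chain contains more than $\ell$ machines. The short pairs are not restricted in any way. For example, the chain length is $1$ if each job is long on at most one machine, and it is at most $2$ if each machine has at most one long job.

In \MA{}~\cite{BCG09,BR23} we are given a directed graph on $n$ vertices, with disjoint sets of sources and sinks. A solution consists of vertex-disjoint arborescences, one rooted at each source, whose leaves are sinks. We seek to maximize the smallest out-degree of a non-sink vertex in the solution.

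\subsection{Our Contributions}
\label{sec:contributions}

Our algorithms are randomized but never err, and running times are in expectation. The main result is the following trade-off.

\begin{theorem}
\label{thm:main}
For every fixed $\ell\ge1$ there is a constant $c$ such that the following holds. Let $q\ge1$ and $1\le\sigma\le\log n$ be integers, and let $\alpha\ge(2^\sigma(\log n)^q)^c$. Given a \SC{} instance and a target $\tau\le\cmins$ for which the chain length is at most $\ell$, an allocation with minimum load at least $\tau/\alpha$ can be found in time
\[
n^{O\left(q\,(\log n/\sigma)^{\frac12+\frac1{2q}}\right)}
\]
times a polynomial in the input length.
\end{theorem}

Two choices of the parameters are of particular interest. For fixed $\epsilon\in(0,\frac12]$ and large $n$, take $\sigma=\lfloor\epsilon\log n/(2c)\rfloor$ and $q=\lceil\log(1/\epsilon)\rceil$. For fixed $\delta>0$, take $\sigma=1$ and $q=\lceil1/(2\delta)\rceil$. The resulting bounds appear in Table~\ref{tab:results}. For arborescences they hold with no assumption on the instance.

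\begin{theorem}
\label{thm:arb}
For every fixed $\epsilon\in(0,\frac12]$, \MA{} has an $n^\epsilon$-approximation with running time $n^{O(\epsilon^{-1/2}\log(1/\epsilon))}$. For every fixed $\delta>0$, it has a polylogarithmic approximation with running time $n^{O((\log n)^{1/2+\delta})}$.
\end{theorem}

\begin{table}[tbh]
\centering
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|c|}
\hline
Ratio & Previous time~\cite{BCG09,CCK09} & This paper\\
\hline
$n^\epsilon$ & $n^{O(1/\epsilon)}$ & $\boldsymbol{n^{O(\epsilon^{-1/2}\log(1/\epsilon))}}$\\
\hline
$\mathrm{polylog}\,n$ & $n^{O(\log n/\log\log n)}$ & $\boldsymbol{n^{O((\log n)^{1/2+\delta})}}$\\
\hline
\end{tabular}
\caption{\small Running times without advice, for \MA{} and for \SC{} with bounded chain length.}
\label{tab:results}
\end{table}

We do not obtain these bounds for \SC{} instances of unbounded chain length, and we prove nothing new about \MM{}. Section~\ref{sec:discussion} explains where the bound on chains is used.

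\paragraph{Organization.}
The rest of this section describes the method and earlier work. Section~\ref{sec:trees} contains the tree algorithm, which is the heart of the paper. Section~\ref{sec:santa} derives Theorem~\ref{thm:main} from it, and Section~\ref{sec:arb} derives Theorem~\ref{thm:arb}. Open questions are collected in Section~\ref{sec:discussion}.

\subsection{Techniques}
\label{sec:tech}

\paragraph{Sparse trees.}
We search for a tree that may reuse vertices. A vertex may appear up to $A^j$ times at distance $j$ below any node, where $A$ is roughly $n^\epsilon$. Random thinning later removes the repetitions. A natural recursion finds such a tree. It builds the subtrees of the children one after another, and forbids a vertex once it has been used too often. Each layer multiplies the number of calls by $n$. Answers cannot simply be stored, since the forbidden set changes from call to call.

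\paragraph{Free vertices and cores.}
We handle a block of $s$ layers at once. Suppose that a tree has fewer than $M$ nodes at each depth of the block. For each vertex $u$ of the block we try to build $M$ nearly disjoint trees rooted at $u$. If we succeed, then $u$ is \emph{free}. It can be treated as a leaf, because a random one of its trees can be attached later, whatever its ancestors turn out to be. If we fail, the overused vertices form a small \emph{core}, which a substantial part of every true solution below $u$ must meet.

\paragraph{Crossing a block.}
Following cores, we reach a set of candidates below the block that is at most $M^s$ times larger than a solution needs. We solve \emph{all} of these candidates together, with one recursive call each. Those that fail are blocked by a smaller set further down, and we solve that set as well. The excess shrinks by a factor of about $A$ per layer, so it vanishes after about $s\log M/\log A$ layers. It remains to connect $u$ to the solved vertices. This is a problem of smaller depth, and it requires no further calls below the block.

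If depth $t$ is divided into $R$ blocks, then $s=t/R$ and $\log M=(\log n)/R$, so the new depth is about $t/(\epsilon R^2)$. The depth thus decreases as soon as $R$ exceeds $\sqrt{1/\epsilon}$.

\subsection{Prior Work}
\label{sec:related}

\paragraph{Max-min fair allocation.}
Bez\'akov\'a and Dani~\cite{BD05} proved that ratios below $2$ are NP-hard. Bansal and Sviridenko~\cite{BS06} showed that the configuration LP has a polynomial integrality gap. The trade-off of~\cite{CCK09} was extended to submodular valuations by Bamas, Morell, and Rohwedder~\cite{BMR25}. Chen et al.~\cite{CFHLZ26} recently obtained an $O(\sqrt m)$-approximation, even for subadditive valuations with demand queries. Bamas et al.~\cite{BLMRS24} showed that improving the factor $2$ of Lenstra, Shmoys, and Tardos~\cite{LST90} for \MM{} would give a constant approximation for \SC{}.

Section~\ref{sec:santa} follows the outline of~\cite{CCK09}. It keeps one size class per machine, passes to layered trees, and serves the machines in rounds.

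\paragraph{Arborescences.}
Bateni, Charikar, and Guruswami~\cite{BCG09} introduced the arborescence problem and rounded a lifted LP whose variables are paths. Bamas and Rohwedder~\cite{BR23} improved the ratio to $\mathrm{poly}(\log\log n)$ in quasi-polynomial time. Bounding congestion below each node, pruning damaged subtrees, and thinning at random are ideas from these works. Our warmup is a recursive greedy procedure in the style of Charikar et al.~\cite{CCC99}. The use of recursive greedy for this problem is reported in~\cite{Bamas25}, where it is credited to Rohwedder.

Bamas~\cite{Bamas25} constructed instances of depth $D$ on which the path hierarchy retains a gap of $n^{\Omega(1/D)}$ for $\Omega(D)$ rounds, and conjectured the same for the Sherali--Adams hierarchy. Our algorithm does not round a hierarchy, so it does not decide that conjecture. It does show that such a gap is no barrier to a smaller exponent (Corollary~\ref{cor:demands}).

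The alternative between many disjoint solutions and a small hitting set is familiar from the sunflower lemma~\cite{ER60}. Passing from failed candidates to the vertices that block them recalls Haxell's argument~\cite{Haxell95}. To our knowledge, using these two ideas to skip layers of the recursion is new.

\paragraph{Trusted advice.}
Besides the result mentioned above, the paper~\cite{SST26} gives advice-based algorithms for \MM{}, and shows that its ratio of $2$ for \SC{} is tight for its oracle. Our algorithms use no advice.

\section{Finding Sparse Trees}
\label{sec:trees}

A \emph{layered graph} is a directed graph on $N$ vertices. Each vertex $v$ has a \emph{depth} $d(v)\in\{0,\dots,D\}$, a \emph{scale} $h(v)\in\{0,\dots,L\}$, and a \emph{demand} $k_v\in\{1,2,4,\dots\}$, where $D,L\ge1$. Every arc $(v,u)$ satisfies
\[
d(u)=d(v)+1\qquad\text{and}\qquad h(u)=h(v)+\log k_v .
\]
A \emph{layer} consists of all vertices with a given depth and a given scale.

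A \emph{$\theta$-arborescence} is an arborescence in this graph in which every non-leaf $v$ has at least $\theta k_v$ children. Let $Z$ be a set of terminals and $F$ a set of forbidden vertices. A \emph{$\theta$-witness for $(v,Z,F)$} is a $\theta$-arborescence rooted at $v$ that has all its leaves in $Z$ and avoids $F$.

The algorithm outputs a weaker object. Fix $\beta\in(0,1]$. A \emph{plan} is a rooted tree whose nodes are labelled by vertices, such that each non-leaf node labelled $v$ has exactly $\lceil\beta k_v\rceil$ children, labelled by distinct out-neighbors of $v$. A node inherits the depth and scale of its label. Since $\lceil\beta k_v\rceil\le k_v$, a plan rooted at $v$ satisfies, for every depth $e$,
\begin{equation}
\label{eq:mass}
\sum_{\text{nodes }y:\ d(y)=e}2^{-h(y)}\le2^{-h(v)} .
\end{equation}
In particular, it has at most $(D+1)2^L$ nodes.

A plan is \emph{$A$-sparse} if, for every node $y$ and every vertex $z$ with $d(z)>d(y)$, at most $A^{d(z)-d(y)}$ descendants of $y$ are labelled $z$. It has \emph{slack at $y$} if the bounds at $y$ hold with an additional factor $\frac12$.

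\begin{theorem}
\label{thm:trees}
Let $q\ge1$ and $1\le\sigma\le L$ be integers, and put
\begin{gather*}
\Lambda=\max\{12,\,D+1,\,L+1,\,\lceil\log 2N\rceil\},\qquad
\beta=\frac1{2(6\Lambda)^q},\qquad
A^*=\frac{2^{\sigma+2}(16\Lambda)^q}{\beta},\\
b=\big\lceil\sqrt{L/\sigma}\,\big\rceil,\qquad
G=\big\lceil(D/b)^{1/q}\big\rceil .
\end{gather*}
There is an algorithm that, given $(v,Z,F)$, either fails or returns an $A^*$-sparse plan rooted at $v$ that has its leaves in $Z$ and avoids $F$. It does not fail if $(v,Z,F)$ has a $\frac12$-witness. Its running time is $(N+2^L)^{O(qGb)}$.
\end{theorem}

\subsection{Warmup: One Layer at a Time}
\label{sec:warmup}

In this subsection $A$ and $\gamma\in(0,1]$ are any numbers with $\gamma A/4\ge2^\sigma$. We measure vertex sets by the weights
\[
\nu(z)=2^{-h(z)}(A/4)^{d(z)},\qquad \nu(B)=\sum_{z\in B}\nu(z).
\]

\begin{lemma}
\label{lem:split}
Let $W$ be a $(\theta_1+\theta_2)$-arborescence, where $\theta_1,\theta_2>0$, and let $B$ be a vertex set. Then $W$ contains, with the same root, either
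\begin{enumerate}
\item[(i)] a $\theta_1$-arborescence that avoids $B$ and whose leaves are leaves of $W$, or
\item[(ii)] a $\theta_2$-arborescence whose leaves are all in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use induction on the height. If the root $v$ is in $B$, then (ii) holds. If it is a leaf outside $B$, then (i) holds. Otherwise $v$ has at least $(\theta_1+\theta_2)k_v$ children. Either at least $\theta_1k_v$ of their subtrees satisfy (i), or at least $\theta_2k_v$ of them satisfy (ii).
\end{proof}

\begin{lemma}
\label{lem:growth}
If all leaves of a $\gamma$-arborescence are at distance at least $j$ from its root $v$, then their total weight is at least $2^{\sigma j}\nu(v)$.
\end{lemma}
\begin{proof}
The children of a non-leaf $u$ have total weight at least $(\gamma A/4)\nu(u)\ge2^\sigma\nu(u)$. The lemma follows by induction on the height.
\end{proof}

The procedure $\Pack$ receives a list of vertices from one layer, possibly with repetitions, a set $F$, and a subroutine $Q$. Let $d$ and $\nu_0$ be the depth and weight of the listed vertices. A call $Q(x,F')$ either fails or returns an $A$-sparse plan rooted at $x$ that avoids $F'$. A vertex $z$ with $d(z)>d$ is \emph{saturated} once the plans returned so far have, in total, at least $A^{d(z)-d}$ nodes labelled $z$. For each $x$ on the list in turn, $\Pack$ calls $Q(x,F\cup B)$, where $B$ is the current set of saturated vertices.

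\begin{lemma}
\label{lem:pack}
Suppose that $\Pack$ has obtained $g$ plans. Then these plans use each vertex $z$ with $d(z)>d$ fewer than $2A^{d(z)-d}$ times in total, and $\nu(B)\le g\nu_0/3$.
\end{lemma}
\begin{proof}
One plan uses $z$ at most $A^{d(z)-d}$ times, and a saturated vertex is never used again. This gives the first statement. By~(\ref{eq:mass}), the saturated vertices of depth $d+j$ have total weight at most $g\nu_0(A/4)^j/A^j=g\nu_04^{-j}$. Summing over $j\ge1$ gives the second.
\end{proof}

For $u\notin Z\cup F$, the procedure $\Branch(u,F,Q)$ runs $\Pack$ on the out-neighbors of $u$. As soon as it has $\lceil\beta k_u\rceil$ plans, it joins them under a root labelled $u$ and returns the result. If the list ends first, it fails.

\begin{lemma}
\label{lem:branch}
A plan returned by $\Branch(u,F,Q)$ is $A$-sparse and has slack at its root. Suppose that $Q(x,F')$ succeeds whenever $x$ is an out-neighbor of $u$, $F'\supseteq F$, and $(x,Z,F')$ has a $\theta$-witness. If $\theta+\gamma\ge2\beta$ and $(u,Z,F)$ has a $(\theta+\gamma)$-witness, then $\Branch(u,F,Q)$ succeeds.
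\end{lemma}
\begin{proof}
A vertex at distance $j\ge1$ from the root is used at most $2A^{j-1}\le A^j/2$ times, which proves the first statement.

Suppose that $\Branch$ fails, having obtained $g<\beta k_u$ plans, and let $B$ be the final saturated set. Let $x$ be a child of $u$ in the witness whose call failed. Then $(x,Z,F\cup B)$ has no $\theta$-witness. By Lemmas~\ref{lem:split} and~\ref{lem:growth}, the subtree of the witness at $x$ contains vertices of $B$ of total weight at least $\nu_0$. These subtrees are disjoint, so by Lemma~\ref{lem:pack} there are at most $g/3$ such children. At most $g$ children had successful calls. Hence $2\beta k_u\le4g/3$, a contradiction.
\end{proof}

Applying $\Branch$ recursively gives an algorithm with $N^{O(D)}$ calls. We now reduce the exponent.

\subsection{Many Layers at a Time}
\label{sec:blocks}

We prove Theorem~\ref{thm:trees}. For $0\le i\le q$ let
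\[
t_i=bG^i,\qquad \theta_i=\beta(6\Lambda)^i,\qquad A_i=2^{\sigma+2}(16\Lambda)^i/\beta .
\]
For $i=1,\dots,q$ we construct a procedure $\Solve_i(v,Z,F)$ with two properties.
\begin{itemize}
\item Any plan it returns is rooted at $v$, is $A_i$-sparse, has its leaves in $Z$, and avoids $F$.
\item It succeeds if $(v,Z,F)$ has a $\theta_i$-witness of height at most $t_i$.
\end{itemize}
Since $t_q\ge D$, $\theta_q=\frac12$ and $A_q=A^*$, the procedure $\Solve_q$ is the required algorithm.

Fix $i$, and set
\[
A=A_i,\quad \gamma=\theta_{i-1},\quad s=G^{i-1},\quad w=\sigma b,\quad M=2^w,\quad \theta(u)=\theta_i-3\gamma\,d(u).
\]
Then $\gamma A/4\ge2^\sigma$, so Section~\ref{sec:warmup} applies. We also have $\theta(u)\ge\theta_i/2\ge2\beta$ and $w\le2L$. The parameters are chosen so that
\begin{equation}
\label{eq:balance}
t_{i-1}=sb\ge s\qquad\text{and}\qquad M^s=2^{\sigma t_{i-1}} .
\end{equation}

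The call $\Solve_i(v,Z,F)$ adds to $F$ all vertices of depth greater than $d(v)+t_i$, and then calls the recursive procedure $\Block(v,F)$. The set $Z$ stays fixed in this recursion.

\paragraph{The procedure $\Block(v,F)$.}
If $v\in F$, fail. If $v\in Z$, return the single node $v$. Otherwise, call a vertex $u\ne v$ reachable from $v$ \emph{near} if
\[
d(u)<d(v)+s\qquad\text{and}\qquad h(u)<h(v)+w,
\]
and \emph{far} otherwise. Everything reachable from a far vertex is far. There are three phases, and the first two use a subroutine $\Jump$ described below.

\begin{enumerate}
\item \emph{Classification.} Consider the near vertices $u\notin Z\cup F$ in order of decreasing depth. Run $\Pack$ on a list of $M$ copies of $u$, with forbidden set $F$ and subroutine $\Branch(\cdot,\cdot,\Jump)$, and stop at the first failure. If there is no failure, declare $u$ \emph{free} and store its $M$ plans. Otherwise, the set $C(u)$ of vertices saturated at the time of the failure is the \emph{core} of $u$.

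\item \emph{Search.} Run $\Branch(v,F,\Jump)$, and fail if it fails. The leaves of the resulting plan are terminals or free vertices.

\item \emph{Completion.} For $e=d(v)+1,\dots,d(v)+s-1$, do the following. At each leaf of depth $e$ with a free label, attach one of the stored plans of that label, chosen uniformly and independently. Repeat the choice for this $e$ until the attached plans use every vertex $z$ with $d(z)>e$ at most $\Lambda A^{d(z)-e}$ times in total. Return the final plan.
\end{enumerate}

\paragraph{The subroutine $\Jump(u,F')$.}
Here $F'\supseteq F$. If $u\in F'$, fail. If $u$ is far, return the result of a new call $\Block(u,F')$. If $u$ is near and is either a terminal or free, return the single node $u$. In the remaining case $u$ has a core, and we proceed as follows.

\begin{enumerate}
\item[(a)] Form the smallest set that contains $u$ and contains $C(z)$ whenever it contains a near vertex $z$ with a core. Let $X_0(u)$ be the set of its far vertices, and initialize $X=X_0(u)$.

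\item[(b)] Go through the layers in order of increasing depth. In each layer, run $\Pack$ on the vertices of $X$ in that layer, with forbidden set $F'$ and subroutine $\Block$. Call a vertex \emph{solved} if its call succeeds. At the end of the run, add the saturated vertices to $X$.

\item[(c)] Let $Z'$ consist of the near terminals, the free vertices, and the solved vertices. Run $\Solve_{i-1}(u,Z',F')$, and fail if it fails. Otherwise, attach to each leaf with a solved label a copy of the plan found for that label in~(b), and return the result.
\end{enumerate}

The classification of a vertex calls $\Jump$ only on deeper vertices, so the definition is not circular. If $i=1$, then $s=1$ and there are no near vertices, so $\Solve_0$ is never needed.

\paragraph{Analysis.}
We show, by induction on $i$ and downward induction on $d(v)$, that every plan returned by $\Block(v,F)$ is $A$-sparse, has its leaves in $Z$, and avoids $F$. We also show that the call succeeds whenever $(v,Z,F)$ has a $\theta(v)$-witness. These statements imply the two properties of $\Solve_i$, and they hold for every outcome of the random choices. The conditions on the leaves and on $F$ are immediate from the construction.

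\begin{claim}
\label{cl:sparse}
Every plan returned by $\Block(v,F)$ is $A$-sparse.
\end{claim}
\begin{proof}
Consider a plan built in step~(c). The attached plans are $A$-sparse by induction. Let $y$ be a non-leaf of the plan returned by $\Solve_{i-1}$, and let $d(z)=d(y)+j$ with $j\ge1$. That plan has at most $A_{i-1}^j$ nodes labelled $z$ below $y$.

Now take a layer of depth $d(y)+a$, where $1\le a<j$. Each solved vertex of this layer occurs at most $A_{i-1}^a$ times below $y$. By Lemma~\ref{lem:pack}, the plans of all solved vertices of the layer together use $z$ at most $2A^{j-a}$ times. There are at most $\Lambda$ layers per depth, and $A=16\Lambda A_{i-1}$. So the number of nodes labelled $z$ below $y$ is at most
\[
A_{i-1}^j+2\Lambda A^j\sum_{a\ge1}(16\Lambda)^{-a}\le A^j/2 .
\]
Thus $\Jump$ returns $A$-sparse plans, as $\Pack$ requires. Together with Lemma~\ref{lem:branch}, this shows that the stored plans and the plan of the search phase are $A$-sparse. It also shows that they have slack at every node whose label is $v$ or near.

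The completion phase changes nothing below a node with a far label. Any other non-leaf $y$ of the final plan is a non-leaf of one of the plans just described. That plan contributes at most $A^j/2$ nodes labelled $z$ below $y$, where $j=d(z)-d(y)$. All other such nodes come from plans attached at depths $e$ with $d(y)<e<d(z)$. Their number is at most
\[
\sum_{e>d(y)}\Lambda A^{d(z)-e}\le2\Lambda A^{j-1}\le A^j/2 .
\]
\end{proof}

\begin{claim}
\label{cl:small}
At the end of step~(b), $\nu(X)\le\frac32M^s\nu(u)$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:pack}, every core satisfies $\nu(C(z))\le M\nu(z)$. The vertices of $C(z)$ are deeper than $z$, so a sequence of cores leaves the near vertices within $s$ steps. More precisely, downward induction on the depth gives $\nu(X_0(z))\le M^{d(v)+s-d(z)}\nu(z)$ for every near vertex $z$ with a core. Hence $\nu(X_0(u))\le M^s\nu(u)$.

By Lemma~\ref{lem:pack} again, each run of $\Pack$ in step~(b) adds at most a third of the weight of the vertices it processes. Each vertex of $X$ is processed once. Therefore $\nu(X)\le\nu(X_0(u))+\nu(X)/3$.
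\end{proof}

The next claim is the main point. After step~(b), the part of the problem that remains is shallow.

\begin{claim}
\label{cl:jump}
If $F'\supseteq F$ and $(u,Z,F')$ has a $(\theta(u)+2\gamma)$-witness, then $\Jump(u,F')$ succeeds.
\end{claim}
\begin{proof}
For far $u$ this follows from the induction hypothesis on $\Block$. For near terminals and free vertices it is trivial. Let $u$ have a core, and assume the claim for all deeper vertices. Let $W$ be the witness.

We first record what a failure certifies. An out-neighbor $x$ of a vertex $z$ satisfies $(\theta(x)+2\gamma)+\gamma=\theta(z)$. So by Lemma~\ref{lem:branch}, if $z$ is a near vertex with a core and $d(z)\ge d(u)$, then $(z,Z,F\cup C(z))$ has no $\theta(z)$-witness. For such $z$ put $B(z)=C(z)$. For an unsolved vertex $z\in X$, let $B(z)\subseteq X$ be the set that was saturated when its call in step~(b) failed. In both cases $B(z)$ consists of vertices deeper than $z$, and
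\begin{equation}
\label{eq:blocked}
(z,Z,F'\cup B(z))\ \text{ has no $\theta(z)$-witness.}
\end{equation}

Let $Y$ be the union of $X$ and the set formed in step~(a). Each $z\in Y\setminus Z'$ is of one of the two kinds above, and $B(z)\subseteq Y$. We show that for every vertex $z$ of $W$ that lies in $Y$, the witness $W$ contains a $2\gamma$-arborescence rooted at $z$ with all leaves in $Y\cap Z'$.

Use downward induction on $d(z)$. If $z\in Z'$, the single vertex $z$ will do. Otherwise, the subtree of $W$ at $z$ is a $(\theta(z)+2\gamma)$-witness for $(z,Z,F')$, because $\theta(z)\le\theta(u)$. By~(\ref{eq:blocked}) and Lemma~\ref{lem:split}, it contains a $2\gamma$-arborescence rooted at $z$ with leaves in $B(z)$. Extend this arborescence at each leaf by the induction hypothesis.

Let $W'$ be the arborescence obtained for $z=u$, and let $B$ be the set of its leaves at distance more than $t_{i-1}$ from $u$. Since $t_{i-1}\ge s$, these leaves are far, so $B\subseteq X$. Suppose that $W'$ contained a $\gamma$-arborescence rooted at $u$ with all leaves in $B$. Lemma~\ref{lem:growth} and~(\ref{eq:balance}) would give
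\[
\nu(X)\ge2^{\sigma(t_{i-1}+1)}\nu(u)\ge2M^s\nu(u),
\]
contradicting Claim~\ref{cl:small}. By Lemma~\ref{lem:split}, $W'$ therefore contains a $\gamma$-witness for $(u,Z',F')$ of height at most $t_{i-1}$. As $\gamma=\theta_{i-1}$, the call in step~(c) succeeds.
\end{proof}

By Claim~\ref{cl:jump} and Lemma~\ref{lem:branch}, the search phase succeeds whenever $(v,Z,F)$ has a $\theta(v)$-witness. This completes the induction.

\begin{claim}
\label{cl:time}
$\Solve_q$ runs in expected time $(N+2^L)^{O(qGb)}$.
\end{claim}
\begin{proof}
Consider the completion phase at depth $e$. By~(\ref{eq:mass}), fewer than $M$ nodes of this depth have near labels. The $M$ stored plans of a free vertex together use $z$ at most $2A^{d(z)-e}$ times. So the number of new nodes labelled $z$, divided by $A^{d(z)-e}$, is a sum of independent variables in $[0,1]$ with mean at most $2$. Since $\Lambda\ge12$, Chernoff's bound shows that it exceeds $\Lambda$ with probability at most $2^{-\Lambda}\le1/(2N)$. Each attempt thus succeeds with probability at least $\frac12$.

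The subroutine $\Jump$ does not call the $\Jump$ of its own block again. Hence one call of $\Block$ makes $O(MN^3)$ direct calls to $\Block$ and to $\Solve_{i-1}$, and does $(N+2^L)^{O(1)}$ further work. Each recursive call of $\Block$ is made on a far vertex, so it increases the depth by at least $s$ or the scale by at least $w$. The recursion therefore has at most $t_i/s+L/w+1\le Gb+b+1$ levels. It follows that the time of $\Solve_i$ is at most $(N+2^L)^{O(Gb)}$ times that of $\Solve_{i-1}$, where the latter is taken to be $1$ for $i=1$.
\end{proof}

This proves Theorem~\ref{thm:trees}.

\section{The Santa Claus Problem}
\label{sec:santa}

We now prove Theorem~\ref{thm:main}. Scale the values so that $\tau=1$, and let $L=\lceil\log n\rceil$. Call a quantity \emph{moderate} if it is at most $(2^\sigma(\log n)^q)^{O(1)}$, with an exponent that depends only on $\ell$. We will need $\alpha$ to exceed a fixed number of moderate quantities, and this determines the constant $c$.

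\subsection{Size Classes}

For $0\le a\le L$, the \emph{class} $(i,a)$ is the set of jobs $j$ that are short on $i$ and satisfy $2^{-a-1}<p_{ij}\le2^{-a}$. We consider only nonempty classes, and these have $2^{a+1}>\alpha$. The demand $k_a$ of the class is the largest power of two not exceeding $2^a/(4(L+1))$. Thus
\begin{equation}
\label{eq:demand}
k_a>\frac{2^a}{8(L+1)}>\frac{\alpha}{16(L+1)} ,
\end{equation}
so we may assume that all demands exceed any given moderate quantity.

Suppose that a machine has no long job in an optimal allocation. Its jobs of value at most $2^{-L-1}$ contribute at most $\frac12$. So one of its classes contributes at least $1/(2(L+1))$, and hence at least $2k_a$ jobs. We fix, for the analysis, an allocation $O$ in which every machine has either one long job or at least $2k_a$ jobs of one class $(i,a)$.

\subsection{Serving a Fraction of the Machines}

\begin{lemma}
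\label{lem:augment}
There is a moderate $K$ with the following property. Let $H$ and $S\ne\emptyset$ be disjoint sets of machines, and suppose we are given a matching of $H$ to long jobs. Within the time bound of Theorem~\ref{thm:main} we can find sets $S'\subseteq S$ and $R\subseteq H\cup S'$ with $|S'|\ge|S|/K$, together with an allocation in which
\begin{itemize}
\item every machine in $(H\cup S')\setminus R$ has a long job, and
\item every machine $i\in R$ has at least $\lfloor k_a/K\rfloor$ jobs of some class $(i,a)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The layered graph.} Form a directed graph on the machines of $H\cup S$, their classes, and all jobs. A machine points to itself, to its long jobs, and to its classes. A class points to its jobs. A matched job points to its machine, and the unmatched jobs are the terminals. Machines and jobs have demand $1$.

Let $r=2\ell+2$ and $D=r(\lceil L/\sigma\rceil+1)$. For each vertex $x$, take copies $(x,d,h)$ with $1\le d\le D$ and $0\le h\le L$. Keep a copy only if either $x$ is a class and $r\mid d$, or $x$ is not a class and $r\nmid d$. Each arc $(x,x')$ yields the arcs from $(x,d,h)$ to $(x',d+1,h+\log k_x)$ between kept copies. The root of $i\in S$ is $(i,1,0)$. This layered graph has $N=n^{O(1)}$ vertices. In Theorem~\ref{thm:trees}, $A:=A^*$ and $1/\beta$ are moderate, and
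\[
qGb=O\big(q(\log n/\sigma)^{\frac12+\frac1{2q}}\big).
\]

\emph{Witnesses.} In the graph before copying, select the arcs from matched jobs to their machines, and the arcs that describe $O$. The latter lead from a machine to its long job, or from a machine to its class and on to its jobs. Every vertex has at most one selected incoming arc, and the machines of $S$ have none. So the parts reachable from $S$ are disjoint arborescences whose leaves are terminals.

At each class, keep only the $k_a$ children with the fewest leaves below them. Since there were at least $2k_a$ children, each kept child had at most a $1/k_a$ fraction of the leaves of its parent. The product of the demands along any remaining path is therefore at most $n$. As $k_a\ge2^\sigma$, such a path contains at most $L/\sigma$ classes.

Each maximal class-free segment of a path is a chain, so it has at most $2\ell+1=r-1$ vertices. Using the loop at the machine just before each class, we can place all classes at depths divisible by $r$. The roots thus have pairwise disjoint $1$-witnesses in the layered graph.

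\emph{Packing.} Run $\Pack$ on the roots, with $F=\emptyset$ and the algorithm of Theorem~\ref{thm:trees} as its subroutine. Let $S_0\subseteq S$ be the set of machines whose call succeeds. If a call fails, then by Lemmas~\ref{lem:split} and~\ref{lem:growth} with $\gamma=\frac12$, the corresponding witness contains saturated vertices of total weight at least that of its root. By Lemma~\ref{lem:pack}, at most $|S_0|/3$ calls fail. Hence $|S_0|\ge|S|/2$. The resulting forest uses each vertex $z$ at most $2A^{d(z)-1}$ times.

\emph{Thinning.} Keep each child of each class node independently with probability $\pi=A^{-r}$, and delete the subtrees of the other children. Fix a vertex $z$. For a node $y$ with $j=d(z)-d(y)\ge0$, let $Y_y$ be the number of nodes labelled $z$ that remain connected to $y$ in the subtree of $y$. A path of length $j$ is thinned at least $\lfloor j/r\rfloor$ times, so sparsity gives $\mathbb E Y_y\le A^r$. Likewise, the count $Y$ for the whole forest has mean at most $2A^r$.

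Let $\lambda=1/(3DA^r)$. We claim that
\[
\mathbb E\,e^{\lambda Y_y}\le\exp\big(\lambda(1+1/D)^j\,\mathbb E Y_y\big).
\]
This is trivial for $j=0$. For $j\ge1$, let $x$ be a child of $y$ that is kept with probability $\pi'\in\{\pi,1\}$, and put $u=\lambda(1+1/D)^{j-1}\mathbb EY_x\le1/D$. By induction, $x$ contributes a factor of at most
\[
1+\pi'(e^u-1)\le\exp\big(\pi'u(1+1/D)\big).
\]
Multiplying over the children proves the claim. It follows that $\mathbb E\,e^{\lambda Y}\le e^{2/D}\le e$. So with probability at least $\frac34$, every vertex is used at most $3DA^r\ln(4eN)$ times.

By Chernoff's bound and~(\ref{eq:demand}), with probability at least $\frac34$ every class node keeps at least $\pi\beta k_a/2$ children. We repeat the thinning until both events occur. Summing over the copies, each job then labels at most $K_1$ nodes, for a moderate integer $K_1$.

\emph{Rounding.} Start from the given matching, viewed as a fractional allocation. For every arc of the thinned forest from a machine $i$, or from one of its classes, to a job $j$, give $i$ an additional $1/K_1$ of $j$. For every arc from a job $j$ to its machine $i$, take $1/K_1$ of $j$ away from $i$. All amounts remain nonnegative. Each matched job is still allocated exactly once, and each unmatched job at most once.

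Let $R$ be the set of machines that have a class node in the thinned forest, and choose one such class for each of them. A machine of $R$ receives a total amount of at least $\pi\beta k_a/(2K_1)$ from its chosen class. A machine of $H\setminus R$ still has a total amount of $1$ of long jobs, because every visit to it continues to a long job. A machine of $S_0\setminus R$ has $1/K_1$ of a long job.

Put $K=2K_1/(\pi\beta)$. By the integrality of bipartite flows, there is an integral allocation that gives $\lfloor k_a/K\rfloor$ jobs of its class to each machine of $R$, and gives a long job to each machine of $H\setminus R$ and to at least $|S_0\setminus R|/K_1$ machines of $S_0\setminus R$. Let $S'$ consist of these last machines together with $S_0\cap R$. Then $|S'|\ge|S_0|/K_1\ge|S|/K$.
\end{proof}

\subsection{Serving All Machines}

We maintain an allocation and a partition of the machines into three sets. Each machine of $H$ has one long job, each machine of $P$ has a \emph{bundle} of jobs from one of its classes, and the machines of $S$ have nothing. Initially all machines are in $S$. Let $T=\lceil2K\ln m\rceil+1$ and $\xi=1/(2T)$. While $S\ne\emptyset$, perform the following round.

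\begin{enumerate}
\item Apply Lemma~\ref{lem:augment} to $H$ and $S$, ignoring the bundles. This gives $S'$, $R$ and a second allocation.

\item Take $1-\xi$ times the current allocation plus $\xi$ times the second. Every machine of $H\setminus R$ has one unit of long jobs in this mixture. By flow integrality, we can round it to an allocation in which these machines have one long job each, and each machine of $P\cup R$ has its fractional number of class jobs, rounded down. Discard all other assignments.

\item The second allocation matches all of $(H\cup S')\setminus R$ to long jobs. Use augmenting paths to extend the present matching of $H\setminus R$ to this set. At most $|S'|$ jobs enter the matching. Remove these jobs from the bundles that contain them.

\item Move $S'\setminus R$ to $H$ and $R$ to $P$. Then return to $S$ every machine that lost two or more jobs in step~3, and release its bundle.
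\end{enumerate}

At most $|S'|/2$ machines return to $S$. So $|S|$ decreases by at least $|S|/(2K)$ per round, and there are at most $T$ rounds.

Consider a bundle of class $(i,a)$ that is present at the end. After the round that created it, it had at least $\xi k_a/K-3$ jobs. Each later round multiplies its size by $1-\xi$ and subtracts at most $2$. Its final size is thus at least
\[
\frac{\xi k_a}{2K}-3T\ge\frac{k_a}{8TK},
\]
where we used~(\ref{eq:demand}) and the fact that $24T^2K$ is moderate. Each job of the bundle has value more than $2^{-a-1}$. By~(\ref{eq:demand}), the load of the machine is at least $1/(128(L+1)TK)\ge1/\alpha$. Every other machine has a long job. This proves Theorem~\ref{thm:main}.

\section{Max-Min Degree Arborescence}
\label{sec:arb}

We first treat the version with individual demands studied in~\cite{Bamas25}. Here each non-sink $v$ asks for out-degree $k_v$.

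\begin{corollary}
\label{cor:demands}
Let $q,\sigma,\alpha$ be as in Theorem~\ref{thm:main} with $\ell=1$. Suppose that $k_v>\alpha$ for every non-sink $v$, and that some solution meets all the demands. Then a solution in which each non-sink $v$ has out-degree at least $k_v/\alpha$ can be found within the time bound of that theorem.
\end{corollary}

\begin{proof}
We use the standard reduction~\cite{BCG09,BR23}. Create a machine for each non-sink and a job for each vertex. Delete all loops and all arcs entering sources. Machine $v$ has value $1/k_v$ for the jobs of its out-neighbors. If $v$ is not a source, it also has value $1$ for its own job. All other values are $0$.

Given a solution, let each of its non-sinks take the jobs of its children, and let every other machine take its own job. This shows that $\cmins\ge1$. For $\tau=1$ the long pairs form a matching, so the chain length is $1$.

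Take an allocation with minimum load at least $1/\alpha$, and select the arc $(v,u)$ whenever machine $v$ receives job $u$. Every vertex has at most one selected incoming arc, and sources have none. So the parts reachable from the sources are disjoint arborescences. A non-sink $v$ in these parts gets no value from its own job, and therefore has at least $k_v/\alpha$ children.
\end{proof}

For example, suppose that the depth $D$ is a large constant and all demands are $n^{\Omega(1/D)}$, as in~\cite{Bamas25}. For any sufficiently small fixed $\eta>0$, the ratio $n^{\eta/D}$ is attained in time $n^{O(\sqrt D\log D)}$.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:arb}:}
Choose $q,\sigma,\alpha$ as in Section~\ref{sec:contributions}. A maximum flow computation finds disjoint paths from the sources to sinks, if they exist. These paths are an $\alpha$-approximation when the optimum is at most $\alpha$. For each integer $k$ with $\alpha<k\le n$, also apply Corollary~\ref{cor:demands} with all demands equal to $k$. Abandon a value of $k$ if the packing step of Lemma~\ref{lem:augment} ever yields $|S_0|<|S|/2$, which happens only when $k$ exceeds the optimum. Return the best solution found. \hfill\eod

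\section{Discussion}
\label{sec:discussion}

The known algorithms for max-min arborescences spend a factor of $n$ per layer of the solution. We showed that this is not necessary: an exponent of about $\sqrt{1/\epsilon}$ suffices for ratio $n^\epsilon$, both for arborescences and for \SC{} with bounded chain length.

The main question is whether the restriction on chains can be removed. Theorem~\ref{thm:trees} allows congestion to grow by a factor $A$ per layer, and we pay for this by thinning at the class nodes. A chain contains no class nodes, so its length enters the exponent of the ratio. In~\cite{CCK09}, long chains are handled by flows, and we do not know how to combine flows with cores.

It is also natural to ask whether the exponent $\frac12$ can be lowered, and whether the $\mathrm{poly}(\log\log n)$ ratio of~\cite{BR23} is attainable in comparable time. Finally, in the model of~\cite{SST26}, one would like to know how running time trades against the amount of advice, between no bits and one bit per machine.

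\end{document}
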